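\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{definition}{Definition}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{conjecture}{Conjecture}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}

\title[The full restriction range for straight phases]{The full restriction range in $\R^4$ and beyond for H\"ormander operators with straight characteristics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider positive definite H\"ormander operators in $\R^n$, $n\ge3$, whose characteristic curves are straight lines. We prove that they are bounded on $L^p$ for all $p>\frac{2n}{n-1}$ whenever the phase satisfies Bourgain's condition, which is known to be necessary. In $\R^4$ this gives the optimal range $p>\frac83$ for a class of variable-coefficient operators that contains the extension operator of every smooth positively curved hypersurface. The proof takes as input OpenAI's local smoothing theorem for the flat wave equation. Its main step is a variable-coefficient square function estimate at the critical exponent. Off-diagonal estimates and Carleson--Sj\"olin operators of projective Finsler metrics are also studied.
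\end{abstract}

\maketitle

\section{Introduction}

The size of an oscillatory integral depends on the arrangement of the tubes that carry its wave packets, and on the interference between the packets that meet at a point. With variable coefficients, either can spoil the estimates expected in the translation-invariant case. This paper shows that, for a positive definite phase with straight tubes, interference costs essentially nothing at the critical exponent. It also determines exactly when the arrangement of the tubes is harmless.

The model is the extension operator of a smooth hypersurface $S=\{(\xi,h(\xi)):|\xi|\le1\}\subset\R^n$ with $\nabla^2h>0$,
\[
E_Sf(x,t)=\int_{|\xi|\le1}e^{i(x\cdot\xi+th(\xi))}f(\xi)\,d\xi .
\]
Stein \cite{Ste} made the following prediction.

\begin{conjecture}[Restriction conjecture]\label{conj:res}
If $p>\frac{2n}{n-1}$, then $\|E_Sf\|_{L^p(\R^n)}\lesssim_p\|f\|_{L^p}$.
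\end{conjecture}

In $\R^4$, Guth \cite{Gut} proved this for $p>\frac{14}{5}$. Building on the method of Wang and Wu \cite{WW}, Borges et al.\ \cite{BCCLXZ} reached $p>2+\frac{200}{251}$, and Moreira \cite{Mor} reached $p>2+\frac{356}{447}$. More recently, OpenAI \cite{OAI} proved Sogge's local smoothing conjecture for the Euclidean wave equation in every dimension; see \cite{Wan} for an exposition. By the implications in \cite{Sog,Tao}, this settles the Bochner--Riesz conjecture, as well as Conjecture~\ref{conj:res} for the sphere and the paraboloid.

The next question, which goes back to H\"ormander \cite{Hor}, is which operators with variable coefficients obey the same bounds. Let $\Omega\subset\R^n$ and $\Omega'\subset\R^{n-1}$ be open balls, let $\phi$ be real and smooth near $\overline\Omega\times\overline{\Omega'}$, and let $a\in C_c^\infty(\Omega\times\Omega')$. For $\lambda\ge1$ put $\phi^\lambda(z,\xi)=\lambda\phi(z/\lambda,\xi)$ and
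\[
T^\lambda f(z)=\int_{\Omega'} e^{i\phi^\lambda(z,\xi)}a(z/\lambda,\xi)f(\xi)\,d\xi .
\]
We always assume that $\partial_z\partial_\xi\phi$ has rank $n-1$. The level sets of $\nabla_\xi\phi(\cdot,\xi)$ are then curves, called the \emph{characteristics with parameter $\xi$}.

\begin{definition}
Let $H=\nabla_\xi^2\phi$, and let a dot denote differentiation along the characteristics. The phase $\phi$ is \emph{positive definite} if $\dot H$ is everywhere a definite matrix. It satisfies \emph{Bourgain's condition} if $\ddot H$ is everywhere a scalar multiple of $\dot H$. It is \emph{straight} if its characteristics are line segments.
\end{definition}

For the class of all positive definite phases the optimal range in $\R^4$ is $p>\frac{14}5$, by Guth, Hickman and Iliopoulou \cite{GHI}. Extending work of Bourgain \cite{Bou}, Guo, Wang and Zhang \cite{GWZ} showed that Bourgain's condition is necessary for the full range, and they conjectured that it is sufficient. We state their conjecture in the positive definite case.

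\begin{conjecture}[Guo--Wang--Zhang]\label{conj:GWZ}
If $\phi$ is positive definite and satisfies Bourgain's condition, then $\|T^\lambda f\|_{L^p(\R^n)}\lesssim_\varepsilon\lambda^\varepsilon\|f\|_{L^\infty}$ for all $p>\frac{2n}{n-1}$ and $\varepsilon>0$.
\end{conjecture}

We prove a stronger form of this conjecture for all straight phases.

\begin{theorem}\label{thm:main}
Let $n\ge3$, and let $\phi$ be a straight positive definite phase satisfying Bourgain's condition. Then, for every $\varepsilon>0$,
\begin{equation}\label{eq:endpoint}
\|T^\lambda f\|_{L^{\frac{2n}{n-1}}(\R^n)}\lesssim_\varepsilon\lambda^\varepsilon\|f\|_{L^{\frac{2n}{n-1}}(\Omega')} .
\end{equation}
For every $p>\frac{2n}{n-1}$ one has, uniformly in $\lambda\geq 1$,
\begin{equation}\label{eq:global}
\|T^\lambda f\|_{L^p(\R^n)}\lesssim_p\|f\|_{L^p(\Omega')} .
\end{equation}
\end{theorem}

In $\R^4$ the range is $p>\frac83\approx2.667$, against $2+\frac{356}{447}\approx2.796$ in \cite{Mor}. Taking $\phi=x\cdot\xi+th(\xi)$ and letting $\lambda\to\infty$ gives Conjecture~\ref{conj:res} for every smooth $S$. For the sphere, the paraboloid and the Euclidean distance phase, the conclusion already follows from \cite{OAI}. The point of Theorem~\ref{thm:main} is that the phase may depend nonlinearly on $z$ and need not have any symmetry. Section~\ref{sec:examples} gives examples that depend on arbitrary functions. The subclass in which all characteristics with the same parameter are parallel was studied, in a smaller range of $p$, by Gao, Li and Wang \cite{GLW}.

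The off-diagonal estimates follow at once.

\begin{corollary}\label{cor:off}
Let $\phi$ be as in Theorem~\ref{thm:main}. If $p\ge\frac{2n}{n-1}$ and $q'\le\frac{n-1}{n+1}p$, then $\|T^\lambda f\|_{L^p}\lesssim_\varepsilon\lambda^\varepsilon\|f\|_{L^q}$. If both inequalities are strict, the factor $\lambda^\varepsilon$ can be omitted.
\end{corollary}

The control of interference does not need Bourgain's condition. Fix an integer $m>n$ and set
\[
S_\lambda f(z)^2=\lambda^{-\frac{n-1}2}\int_{\R^{n-1}}\Big|\int_{\Omega'} e^{i(\phi^\lambda(z,\xi)+v\cdot\xi)}f(\xi)\,d\xi\Big|^2\Big(1+\frac{|v|^2}{\lambda}\Big)^{-m}dv .
\]
By Lemma~\ref{lem:avg} below, $(S_\lambda f)^2\sim\sum_\theta(S_\lambda f_\theta)^2$, where the $f_\theta$ are the pieces of $f$ on caps of radius $\lambda^{-1/2}$. Thus $S_\lambda f$ is the usual square function, averaged at the scale on which it is locally constant.

\begin{theorem}\label{thm:square}
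Let $n\ge3$, let $\phi$ be any straight positive definite phase, and let $p=\frac{2n}{n-1}$. Then, for all $\varepsilon,N>0$,
\[
\|T^\lambda f\|_{L^p(\R^n)}\lesssim_{\varepsilon,N,m}\lambda^\varepsilon\|S_\lambda f\|_{L^p(\lambda\Omega)}+\lambda^{-N}\|f\|_{L^2}.
\]
\end{theorem}

The proof has three parts. In Section~\ref{sec:averaged} we use refined decoupling to upgrade the local smoothing estimate for the Schr\"odinger equation, so that it sees only local $L^2$ averages of the data. In Section~\ref{sec:square} we pass from unit scale to scale $\lambda^{1/2}$ in boundedly many steps. At each step $T^\lambda f$ is modelled by a family of free Schr\"odinger waves. In Section~\ref{sec:main} we show that Bourgain's condition forces the characteristics with a given parameter to be concurrent, and we prove the resulting Kakeya estimate.

Comparing with a model at small scales and iterating is a familiar device for decoupling inequalities \cite{PS,BHS}. For a square function all directions must be compared with one model simultaneously, and this is where straightness enters. The passage from square function and Kakeya estimates to restriction is classical; see \cite{Car}. The use of a projective map to exchange Kakeya and Nikodym configurations comes from \cite{Tao}.

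Our results depend on the preprint \cite{OAI}, of which we use only Theorem~\ref{thm:LS} below. We do not prove Conjecture~\ref{conj:GWZ} in full. Our theorems extend trivially to phases that become straight after a diffeomorphism in $z$, but not every phase satisfying Bourgain's condition is of this kind \cite{Nad}. We also do not remove the factor $\lambda^\varepsilon$ on the line $q'=\frac{n-1}{n+1}p$.

\medskip
\noindent\textbf{Notation.}
\begin{itemize}
\item We put $d=n-1$, $p_0=\frac{2n}{n-1}=2+\frac2d$, $q_0=\frac{p_0}2=1+\frac1d$ and $p_1=2+\frac4d$. Points of $\R^n$ are written $z=(x,t)\in\R^d\times\R$.
\item $A\lesssim B$ means $A\le CB$, with $C$ independent of the functions and of the scales $\lambda,R,r,\delta$. We write $A\sim B$ if $A\lesssim B\lesssim A$. The arbitrarily small number $\varepsilon$ may change from line to line.
\item $U(t)$ is the Fourier multiplier $e^{it|\xi|^2/2}$ on $\R^d$.
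\item A partition of unity \emph{at scale $1/r$} is a smooth one, formed by the lattice translates $\chi_\tau$ of one bump function of width $\sim1/r$. The centre of $\chi_\tau$ is $\xi_\tau$.
\end{itemize}

\section{Preliminaries}

For $r\ge1$ and $h\in L^2(\R^d)$ we define
\[
w_r(v)=r^{-d}\Big(1+\frac{|v|^2}{r^2}\Big)^{-m},\qquad
\mathcal Fh(v)=\int e^{iv\cdot\xi}h(\xi)\,d\xi,\qquad
[h]_r^2=\int|\mathcal Fh|^2w_r .
\]
Thus $S_\lambda f(z)=[e^{i\phi^\lambda(z,\cdot)}f]_{\sqrt\lambda}$. If $g=\mathcal Fh$, then $(|g|^2*w_r)(x)=[e^{ix\cdot\xi}h]_r^2$. We shall often use that
\begin{equation}\label{eq:w}
w_r(v+v')\lesssim\Big(1+\frac{|v'|}r\Big)^{2m}w_r(v),\qquad w_r\le\Big(\frac{r'}{r}\Big)^dw_{r'}\quad(r\le r').
\end{equation}

\begin{lemma}[Local averages]\label{lem:avg}\leavevmode
\begin{enumerate}[label=(\roman*)]
\item If $|\partial^\gamma b|\lesssim r^{|\gamma|}$ for $|\gamma|\le m$ on the $r^{-1}$-neighbourhood of $\operatorname{supp}h$, then $[bh]_r\lesssim[h]_r$.
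\item If $\{\chi_\tau\}$ is a partition of unity at scale $1/s$, with $s\le r$, then $[h]_r^2\sim\sum_\tau[\chi_\tau h]_r^2$.
\item If $h$ is supported in a ball of radius $O(1/r)$, then $|\int h|\lesssim[h]_r$.
\end{enumerate}
\end{lemma}

\begin{proof}
After a dilation we may take $r=1$, and then $[h]_1$ is a multiple of the Sobolev norm $\|h\|_{H^{-m}}$. Part (i) is dual to the Leibniz rule in $H^m$, after multiplying $b$ by a cutoff. Part (ii) is dual to the inequalities
\[
\Big\|\sum_\tau\chi_\tau g_\tau\Big\|_{H^m}^2\lesssim\sum_\tau\|g_\tau\|_{H^m}^2,\qquad
\sum_\tau\|\tilde\chi_\tau g\|_{H^m}^2\lesssim\|g\|_{H^m}^2,
\]
where $\tilde\chi_\tau$ is a slightly larger bump function equal to $1$ on $\operatorname{supp}\chi_\tau$. Both follow from the Leibniz rule and bounded overlap. For (iii), pair $h$ with a bump function.
\end{proof}

The following is our main external input.

\begin{theorem}[Theorem 1.1, \cite{OAI}]\label{thm:LS}
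For every $n\ge2$ and $\varepsilon>0$,
\[
\big\|e^{it\sqrt{-\Delta}}F\big\|_{L^{p_0}(\R^n\times[1,2])}\lesssim_\varepsilon\|F\|_{W^{\varepsilon,p_0}(\R^n)} .
\]
\end{theorem}

We need only its standard consequence for the Schr\"odinger equation.

\begin{lemma}\label{lem:schr}
If $\widehat g$ is supported in a fixed ball, then for $R\ge1$ and $\varepsilon>0$,
\[
\int_{|t|\le R}\|U(t)g\|_{p_0}^{p_0}\,dt\lesssim R^{1+\varepsilon}\|g\|_{p_0}^{p_0}.
\]
The same holds for $\ell^2$-valued $g$.
\end{lemma}

\begin{proof}
Bounded times are trivial, so let $R$ be large. Let $\chi\neq0$ be a Schwartz function on $\R$ with Fourier support in $[-1,1]$, and put $F(x,y)=g(x)\chi(y)e^{iRy}$. For bounded $\xi$ and $\eta$,
\[
\sqrt{|\xi|^2+(R+\eta)^2}=R+\eta+\frac{|\xi|^2}{2R}+O(R^{-2}),
\]
and every derivative of the remainder is $O(R^{-2})$. For $|t|\le R$, the exponential of $\pm iRt$ times the remainder, smoothly cut off to a bounded set, is therefore a uniformly bounded $L^{p_0}$ multiplier. Hence $\|U(t)g\|_{p_0}\lesssim\|e^{iRt\sqrt{-\Delta}}F\|_{p_0}$. Rescaling Theorem~\ref{thm:LS} gives
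\[
\int_T^{2T}\|U(t)g\|_{p_0}^{p_0}\,dt\lesssim TR^\varepsilon\|g\|_{p_0}^{p_0}\qquad(1\le T\le R/2).
\]
Sum over dyadic $T$, and treat negative times by complex conjugation. The $\ell^2$-valued form follows from Khintchine's inequality.
\end{proof}

Next we recall the wave packet decomposition. Let $r=\sqrt R$, let $\widehat g$ be supported in a fixed ball, and let $g_\theta$ be the pieces of $g$ given by a frequency partition of unity at scale $1/r$. Expanding each $\widehat{g_\theta}$ in a Fourier series gives
\[
g=\sum_Tc_T\varphi_T,\qquad c_T=g_\theta(\nu),\qquad
\varphi_T(x)=e^{i\xi_\theta\cdot(x-\nu)}\varphi\Big(\frac{x-\nu}r\Big).
\]
Here $T=(\theta,\nu)$, the point $\nu$ runs over a lattice of spacing $\sim r$, and $\varphi$ is a fixed Schwartz function with compact Fourier support. Moreover $\sum_T|c_T|^2\lesssim r^{-d}\|g\|_2^2$. Given $\eta>0$, we identify $T$ with the tube
\[
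\{(x,t):|t|\le R,\ |x-\nu+t\xi_\theta|\le R^{\frac12+\eta}\},
\]
away from which $U(t)\varphi_T$ decays rapidly when $|t|\le R$.

\begin{theorem}[Refined decoupling; Theorem 4.2, \cite{GIOW}]\label{thm:dec}
Let $\varepsilon>0$ and let $\eta>0$ be sufficiently small. Let $\mathbb T$ be a set of such tubes in a ball of radius $O(R)$, with $|c_T|\sim c$ for $T\in\mathbb T$. Let $Y\subset\{|t|\le R\}$ be a union of $r$-cubes, each meeting at most $\mu\ge1$ tubes of $\mathbb T$. Then
\[
\int_Y\Big|\sum_{T\in\mathbb T}c_TU(t)\varphi_T\Big|^{p_1}dx\,dt\lesssim R^\varepsilon\mu^{\frac2d}\,c^{p_1}r^dR\,\#\mathbb T .
\]
\end{theorem}

\section{Local smoothing with averaged data}\label{sec:averaged}

The aim of this section is to replace the data in Lemma~\ref{lem:schr} by their $L^2$ averages at scale $\sqrt R$.

\begin{proposition}\label{prop:averaged}
If the functions $g_\alpha$ have Fourier supports in a fixed ball, then for $R\ge1$ and $\varepsilon>0$,
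\[
\int_{|t|\le R}\int\Big(\sum_\alpha|U(t)g_\alpha|^2\Big)^{q_0}dx\,dt\lesssim R^{1+\varepsilon}\int\Big(\sum_\alpha|g_\alpha|^2*w_{\sqrt R}\Big)^{q_0}dx .
\]
\end{proposition}

By the Khintchine--Kahane inequality it suffices to treat a single function. Put $r=\sqrt R$ and let $Q$ run over a grid of $r$-cubes in $\R^d$. Define
\[
A_Q(g)=\frac1{|Q|}\int_Q|g|^2,\qquad \|g\|_*^{p_0}=\sum_Q|Q|\,A_Q(g)^{q_0}.
\]
Then $\|g\|_*^{p_0}\sim\int(|g|^2*w_r)^{q_0}$, and
\begin{equation}\label{eq:star}
\|g\|_*^{p_0}\le\Big(\sup_QA_Q(g)\Big)^{\frac1d}\|g\|_2^2 .
\end{equation}

\begin{definition}[$\mathbf{LS}(\vartheta)$]
The assertion $\mathbf{LS}(\vartheta)$ holds if, for every $C_0\ge1$ and every Fourier multiplier $P$ with symbol in $C_c^\infty$,
\[
\int_{|t|\le C_0R}\|U(t)Pg\|_{p_0}^{p_0}\,dt\lesssim_{P,C_0}R^{1+\vartheta}\|g\|_*^{p_0}\qquad\text{for all }g\text{ and }R\ge1 .
\]
\end{definition}

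Bernstein's inequality on unit cubes gives $\|Pg\|_{p_0}^{p_0}\lesssim r\|g\|_*^{p_0}$, so $\mathbf{LS}(1)$ follows from Lemma~\ref{lem:schr}. Proposition~\ref{prop:averaged} is therefore a consequence of the next statement.

\begin{lemma}[Bootstrap]\label{lem:boot}
If $\vartheta>0$ and $\mathbf{LS}(\vartheta)$ holds, then $\mathbf{LS}(\frac45\vartheta+\varepsilon)$ holds for every $\varepsilon>0$.
\end{lemma}

The idea is to restart the evolution at a typical time. At that time most of the mass sits where the solution is not large, and Lemma~\ref{lem:schr} applies to this part. The remainder has small mass.

\subsection{Reductions}
For $|t|\le C_0R$ the kernel of $U(t)P$ decays rapidly outside a ball of radius $O(R)$. We may therefore assume that $g$ is supported in a ball of radius $O(R)$ about the origin. The cubes on which $A_Q(g)\le R^{-10d}\sup_{Q'}A_{Q'}(g)$ make an acceptable contribution, by $\mathbf{LS}(1)$. The others fall into $O(\log 2R)$ dyadic classes. After a normalization we may thus assume that on each cube either $g=0$ or $\frac12<A_Q(g)\le1$. Put
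\[
M=\|g\|_2^2\sim\|g\|_*^{p_0},\qquad u(\cdot,t)=U(t)Pg,\qquad \sigma(\cdot,t)=|u(\cdot,t)|^2*w_r .
\]
Note that $M\gtrsim1$ and $\sup_QA_Q(Pg)\lesssim1$. Below, $g_\theta$ and $c_T$ refer to the wave packet decomposition of $Pg$.

\subsection{Two estimates at typical times}
We first claim that
\begin{equation}\label{eq:coarse}
\int_{|t|\le R}\int\sigma^{q_0}\,dx\,dt\lesssim R^{1+\varepsilon}M .
\end{equation}
By Lemma~\ref{lem:avg}, $\sigma\sim\sum_\theta|U(t)g_\theta|^2*w_r$ and $\sum_\theta|g_\theta|^2\lesssim|Pg|^2*w_r$. So \eqref{eq:coarse} follows from Young's inequality and the $\ell^2$-valued form of Lemma~\ref{lem:schr}.

Our second claim is that, for every $\Lambda\ge1$,
\begin{equation}\label{eq:fine}
\iint_{\{|t|\le R,\ \sigma\le\Lambda\}}|u|^{p_1}\,dx\,dt\lesssim R^{1+\varepsilon}\Lambda^{\frac2d}M .
\end{equation}
For $|t|\le R$, the symbol $e^{-it|\xi-\xi_\theta|^2/2}$ satisfies the hypothesis of Lemma~\ref{lem:avg}(i) on the cap $\theta$. Together with Lemma~\ref{lem:avg}(iii), this gives
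\[
|c_T|^2\lesssim(|g_\theta|^2*w_r)(\nu)\lesssim\big(|U(t)g_\theta|^2*w_r\big)(\nu-t\xi_\theta).
\]
Consider an $r$-cube of $\R^n$ containing a point at which $\sigma\le\Lambda$. It meets $O(R^{d\eta})$ tubes for each $\theta$. By \eqref{eq:w} and Lemma~\ref{lem:avg}(ii), the sum of $|c_T|^2$ over all tubes meeting it is $\lesssim R^{C\eta}\Lambda$, where $C=C(m,d)$.

We may discard the packets with $|\nu|\gg R$ and those with $|c_T|\le R^{-10d}$, since their total contribution to \eqref{eq:fine} is $O(1)$. The remaining ones form $O(\log 2R)$ classes $\mathbb T$ in which $|c_T|\sim c$. For each class, Theorem~\ref{thm:dec} applies with $\mu\lesssim R^{C\eta}\Lambda c^{-2}$. Since $c^2r^d\#\mathbb T\lesssim M$, we obtain \eqref{eq:fine} by taking $\eta$ small.

\subsection{Proof of Lemma~\ref{lem:boot}}
Let $\Lambda=R^{d\vartheta/5}$. Sum \eqref{eq:fine} over the thresholds $2^k\Lambda$, $k\geq0$, with weights $2^{-3k}$, and use \eqref{eq:coarse}. We find a time $s\in[0,R]$ such that $u_s=u(\cdot,s)$ and $\sigma_s=\sigma(\cdot,s)$ satisfy
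\begin{equation}\label{eq:typical}
\int\sigma_s^{q_0}\lesssim R^\varepsilon M,\qquad
\int|u_s|^{p_1}\min\Big\{1,\frac\Lambda{\sigma_s}\Big\}^3\lesssim R^\varepsilon\Lambda^{\frac2d}M .
\end{equation}
Let $\psi$ be a Schwartz function with $\int\psi=1$ and Fourier support in the unit ball. Define
\[
\chi=\one_{\{\sigma_s>\Lambda\}}*r^{-d}\psi(\cdot/r).
\]
By \eqref{eq:w}, $\sigma_s(x')\lesssim(1+|x-x'|/r)^{2m}\sigma_s(x)$ for all $x,x'$. The rapid decay of $\psi$ then gives
\begin{equation}\label{eq:chi}
|\chi|^2\lesssim\min\Big\{1,\frac{\sigma_s}\Lambda\Big\},\qquad
|1-\chi|^2\lesssim\min\Big\{1,\frac\Lambda{\sigma_s}\Big\}^3 .
\end{equation}
Also, on each cube $Q$ the function $\sigma_s$ is constant up to a bounded factor, and $A_Q(u_s)\lesssim\sigma_s$ there. Write $u_s=f_1+f_2+f_3$, where
\[
f_1=\chi u_s,\qquad f_2=(1-\chi)u_s\one_{\{|u_s|\le\Lambda^2\}},\qquad f_3=(1-\chi)u_s\one_{\{|u_s|>\Lambda^2\}} .
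\]
If the symbol of $\tilde P$ is in $C_c^\infty$ and equals $1$ on the support of that of $P$, then $u(\cdot,t)=\sum_jU(t-s)\tilde Pf_j$. Put
\[
I_j=\int_{|t|\le C_0R}\|U(t-s)\tilde Pf_j\|_{p_0}^{p_0}\,dt .
\]

For $I_1$ we return to time zero. We have $U(-s)f_1=B(Pg)$, where $B=U(-s)\chi U(s)$ is bounded on $L^2$. The operator $U(-s)e^{i\omega\cdot x}U(s)$ is a modulation composed with a translation of length $|s\omega|$, and $\widehat\chi$ is supported where $|\omega|\le1/r$. Hence $B$ enlarges supports by at most $s/r\le r$, and so $\sup_QA_Q(U(-s)f_1)\lesssim1$. On the other hand, \eqref{eq:chi} and \eqref{eq:typical} give
\[
\|f_1\|_2^2\lesssim\int\sigma_s\min\Big\{1,\frac{\sigma_s}\Lambda\Big\}\le\Lambda^{-\frac1d}\int\sigma_s^{q_0}\lesssim R^\varepsilon\Lambda^{-\frac1d}M .
\]
By \eqref{eq:star} and $\mathbf{LS}(\vartheta)$, we get $I_1\lesssim R^{1+\vartheta+\varepsilon}\Lambda^{-1/d}M$.

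For $I_2$ we have $\|f_2\|_{p_0}^{p_0}\lesssim\Lambda^{4/d}M$. Lemma~\ref{lem:schr} gives $I_2\lesssim R^{1+\varepsilon}\Lambda^{4/d}M$.

For $I_3$, the estimates \eqref{eq:chi} and \eqref{eq:typical} yield
\[
\sup_QA_Q(f_3)\lesssim\Lambda,\qquad
\|f_3\|_2^2\le\Lambda^{-\frac8d}\int|1-\chi|^2|u_s|^{p_1}\lesssim R^\varepsilon\Lambda^{-\frac6d}M .
\]
Applying \eqref{eq:star} and $\mathbf{LS}(\vartheta)$ from time $s$, we get $I_3\lesssim R^{1+\vartheta+\varepsilon}\Lambda^{-5/d}M$.

With our choice of $\Lambda$, each $I_j$ is $\lesssim R^{1+\frac45\vartheta+\varepsilon}M$. This proves Lemma~\ref{lem:boot} and Proposition~\ref{prop:averaged}. \qed

\subsection{A Nikodym estimate}
We record a consequence for tubes.

\begin{lemma}\label{lem:nik}
Let $\Pi\subset\R^n$ be a hyperplane, and consider finitely many lines making an angle $\gtrsim1$ with $\Pi$. Let $T$ run over their $\delta$-neighbourhoods, and put $\rho=\sum_Tm_T\one_T$ with $m_T\ge0$. Then, for $\delta\le s\lesssim1$,
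\[
\int_{\operatorname{dist}(z,\Pi)\le s}\rho^{q_0}\lesssim\delta^{-\varepsilon}s\int_\Pi\rho^{q_0}.
\]
\end{lemma}

\begin{proof}
Take $\Pi=\{t=0\}$, put $R=(s/\delta)^2$, and dilate by $R/s$. The tubes now have radius $r=\sqrt R$ and axes $x=X_T+tV_T$, with $|V_T|\lesssim1$. Let
\[
g_T(x)=m_T^{1/2}e^{-iV_T\cdot x}\varphi\big((x-X_T)/r\big),
\]
where $\widehat\varphi\ge0$ is a bump function supported in a sufficiently small ball about the origin. Then $|U(t)g_T|^2\gtrsim m_T$ on $T\cap\{|t|\le R\}$, while $|g_T|^2*w_r\lesssim m_T\one_{B(X_T,r)}*w_r$. Apply Proposition~\ref{prop:averaged} and Young's inequality.
\end{proof}

\section{Proof of Theorem~\ref{thm:square} and Sharpness}\label{sec:square}

Fix a large integer $J$ and put
\[
K=\lambda^{\frac1{2J+3}},\qquad\kappa=K^{-3},\qquad R=\kappa\lambda=K^{2J}.
\]
We may assume that $\lambda$ is large. Since $S_\lambda f$ decreases when $m$ increases, we may also take $m$ as large as we like in terms of $J$ and $N$. Implicit constants may depend on $J$ and $m$. A term is called \emph{negligible} if it is $O(\lambda^{-A})$ times the appropriate power of $\|f\|_2$, where $A$ can be made arbitrarily large by the choice of $m$.

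\subsection{Localization}
Cover the support of $a$ by $O(\kappa^{-(2d+1)})$ products of balls of radius $\sim\kappa$, and split $f$ accordingly by a partition of unity at scale $\sim\kappa$. By Lemma~\ref{lem:avg}(i), these cutoffs increase $S_\lambda f$ by at most a constant factor. So, at the cost of a factor $K^{C}$ with $C=C(n)$, it suffices to treat one such product.

Make affine changes of the variables $z$ and $\xi$ that move its centre to the origin. Choose the $t$-axis along the characteristic, and use the definiteness of $\dot H$ to arrange that
\[
\partial_x\partial_\xi\phi(0,0)=I,\qquad\partial_t\partial_\xi\phi(0,0)=0,\qquad\partial_t\partial_\xi^2\phi(0,0)=I .
\]
These changes and their inverses are uniformly bounded. They preserve straightness, and they alter $S_\lambda f$ by a bounded factor.

Write $\Phi=\phi^\lambda$ and $\Omega_j=\{|x|\le jR,\ |t|\le R\}$. We may now assume that $f$ is supported where $|\xi|\le\kappa$, and we must estimate $T^\lambda f$ on $\Omega_1$. For $z\in\Omega_{J+1}$ and $|\xi|\lesssim\kappa$,
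\begin{equation}\label{eq:normal}
|\partial_x\partial_\xi\Phi-I|+|\partial_t\partial_\xi\Phi|+|\partial_t\partial_\xi^2\Phi-I|\lesssim\kappa,\qquad|\partial_z\partial_\xi^\gamma\Phi|\lesssim_\gamma1 .
\end{equation}
In particular the characteristics are graphs $x=\ell(t)$ of affine functions with slope $O(\kappa)$. Define
\[
D_r(z)=\big[e^{i\Phi(z,\cdot)}f\big]_r^2 .
\]

\subsection{The passage between consecutive scales}

\begin{proposition}\label{prop:step}
Let $r=K^j$ with $3\le j<J$. Then, for every $\eta>0$,
\[
\int_{\Omega_j}D_r^{q_0}\lesssim\lambda^\eta\int_{\Omega_{j+1}}D_{Kr}^{q_0}+\text{\rm negligible}.
\]
\end{proposition}

\begin{proof}
Put $L=(Kr)^2\le R$ and $W=K^3r$. Then
\begin{equation}\label{eq:scales}
\kappa W=r,\qquad W\le r^2,\qquad\kappa L\le r^2,\qquad L\le r^3,\qquad L/r=W/K .
\end{equation}
Fix an interval $I\subset[-R,R]$ of length $L$ and a time $s\in I$. We shall prove that
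\begin{equation}\label{eq:window}
\int_I\int_{|x|\le jR}D_r(x,t)^{q_0}\,dx\,dt\lesssim\lambda^\eta L\int_{|x|\le(j+1)R}D_{Kr}(x,s)^{q_0}\,dx+\text{negligible}.
\end{equation}
The proposition follows by averaging over $s\in I$ and summing over a boundedly overlapping cover of $[-R,R]$ by such intervals.

\smallskip\noindent\emph{The model.}
Let $\{\chi_\tau\}$ be a partition of unity at scale $1/r$, keeping only the caps that meet the support of $f$. Consider the pairs $\alpha=(\tau,X)$ with $X\in W\mathbb Z^d$ and $|X|\le(j+\frac12)R$. Let $\ell_\alpha(t)=X+(t-s)V_\alpha$ be the characteristic with parameter $\xi_\tau$ through $(X,s)$.

By \eqref{eq:normal}, the map $x\mapsto\nabla_\xi\Phi(x,t;\xi_\tau)$ is uniformly bi-Lipschitz. Hence, for every $\tau$ and every $(x,t)\in\Omega_j$ with $t\in I$, there is an $\alpha=(\tau,X)$ with $|x-\ell_\alpha(t)|\le C_1W$. Here $C_1$ depends only on $d$. Define the free Schr\"odinger waves
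\[
u_\alpha(y,t)=\int e^{i(y\cdot\omega+(t-s)|\omega|^2/2)}\big(\chi_\tau e^{i\Phi(X,s;\cdot)}f\big)(\xi_\tau+\omega)\,d\omega .
\]

Suppose that $z=(\ell_\alpha(t)+y,t)$ with $t\in I$ and $|y|\lesssim W$. For $|\omega|\lesssim1/r$ consider the error in the phase,
\[
E(\omega)=\Phi(z;\xi_\tau+\omega)-\Phi(X,s;\xi_\tau+\omega)-y\cdot\omega-\tfrac12(t-s)|\omega|^2 .
\]
The function $\nabla_\xi\Phi(\cdot\,;\xi_\tau)$ is constant along $\ell_\alpha$, and $|\ell_\alpha(t)+y-X|\lesssim\kappa L+W$. So \eqref{eq:normal} gives
\[
|\nabla E(0)|\lesssim\kappa W,\qquad|\nabla^2E|\lesssim\kappa L+W,\qquad|\partial^\gamma E|\lesssim L+W\quad(|\gamma|\ge3).
\]
By \eqref{eq:scales}, it follows that $|\partial^\gamma E|\lesssim r^{|\gamma|}$ for $1\le|\gamma|\le m$. Applying Lemma~\ref{lem:avg}(i) to $e^{\pm iE}$, we obtain
\begin{equation}\label{eq:model}
\big[\chi_\tau e^{i\Phi(z,\cdot)}f\big]_{r'}^2\sim\big(|u_\alpha(\cdot,t)|^2*w_{r'}\big)(y)\qquad\text{for }r'\in\{r,Kr\}.
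\end{equation}

\smallskip\noindent\emph{Truncation of the data.}
Let $\zeta$ be a smooth cutoff with $0\le\zeta\le1$, equal to $1$ on $B(0,C_1+2)$ and supported in $B(0,C_2)$. Let $P_r$ be a smooth frequency cutoff to $|\omega|\lesssim1/r$ that acts as the identity on all the $u_\alpha$. Put
\[
\tilde u_\alpha(\cdot,t)=U(t-s)P_r\big(\zeta(\cdot/W)\,u_\alpha(\cdot,s)\big).
\]
For $t\in I$ the kernel of $U(t-s)P_r$ decays rapidly beyond distance $O(L/r)=O(W/K)$. Hence $u_\alpha-\tilde u_\alpha$ is negligible for $|y|\le(C_1+1)W$. In the convolution with $w_r$, the part $|v|\ge W$ is negligible too. Lemma~\ref{lem:avg}(ii) and \eqref{eq:model} with $r'=r$ now give, for $(x,t)\in\Omega_j$ with $t\in I$,
\begin{equation}\label{eq:upper}
D_r(x,t)\lesssim\sum_\alpha\big(|\tilde u_\alpha(\cdot,t)|^2*w_r\big)(x-\ell_\alpha(t))+\text{negligible}.
\end{equation}

\smallskip\noindent\emph{Summation over all directions.}
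Put $g_\alpha(x)=e^{-iV_\alpha\cdot x}\tilde u_\alpha(x-X,s)$, which has Fourier support in the unit ball. Because $\ell_\alpha$ is affine, Galilean invariance gives
\begin{equation}\label{eq:gal}
|\tilde u_\alpha(x-\ell_\alpha(t),t)|=|U(t-s)g_\alpha(x)| .
\end{equation}
Use \eqref{eq:upper}, Young's inequality, and Proposition~\ref{prop:averaged} with $L$ in place of $R$. Since $\sqrt L=Kr$, the left side of \eqref{eq:window} is at most a negligible term plus a constant times
\begin{equation}\label{eq:rhs}
\lambda^\eta L\int\Big(\sum_\alpha|g_\alpha|^2*w_{Kr}\Big)^{q_0}dx .
\end{equation}
By Lemma~\ref{lem:avg}(i) applied to $P_r$,
\[
(|g_\alpha|^2*w_{Kr})(x)\lesssim\big(|\zeta(\cdot/W)u_\alpha(\cdot,s)|^2*w_{Kr}\big)(x-X).
\]
On the set $|x-X|\ge2C_2W$ this function has negligible $L^{q_0}$ norm, because $W=K^2\cdot Kr$. There are only $\lambda^{O(1)}$ indices $\alpha$, so all these parts can be discarded. If $|x-X|<2C_2W$, then $|x|\le(j+1)R$, and \eqref{eq:model} with $r'=Kr$ bounds the function by a constant times $[\chi_\tau e^{i\Phi(x,s;\cdot)}f]_{Kr}^2$. Each $x$ lies within $2C_2W$ of $O(1)$ lattice points $X$. By Lemma~\ref{lem:avg}(ii), what remains of the sum in \eqref{eq:rhs} is therefore $\lesssim D_{Kr}(x,s)$. This proves \eqref{eq:window}.
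\end{proof}

\subsection{Iteration}
By Lemma~\ref{lem:avg}(i), (iii) and \eqref{eq:w},
\[
|T^\lambda f|^2\lesssim D_1\le K^{3d}D_{K^3},\qquad D_{K^J}\le\kappa^{-\frac d2}D_{\sqrt\lambda}=\kappa^{-\frac d2}(S_\lambda f)^2 .
\]
Apply Proposition~\ref{prop:step} for $j=3,\dots,J-1$. In the original coordinates, $\Omega_J$ lies in $\lambda\Omega$ when $\lambda$ is large. Summing over the localized pieces, we obtain
\[
\int|T^\lambda f|^{p_0}\lesssim K^{C(n)}\lambda^{J\eta}\int_{\lambda\Omega}(S_\lambda f)^{p_0}+\text{negligible}.
\]
Choose $J$ so large that $K^{C(n)}\le\lambda^{\varepsilon/2}$, and then take $\eta=\varepsilon/(2J)$. Theorem~\ref{thm:square} follows. \qed

\subsection{Sharpness}
The exponent $p_0$ cannot be increased. Take the phase $x\cdot\xi+t|\xi|^2/2$, an amplitude equal to $1$ near the origin, and a small nonnegative bump function $f$. Then $|T^\lambda f|\gtrsim1$ near $z=0$, whereas $S_\lambda f(z)\lesssim(\sqrt\lambda+|z|)^{-d/2}$. For $p>p_0$ this gives $\|S_\lambda f\|_p^p\lesssim\lambda^{\frac n2-\frac{dp}4}$, which is a negative power of $\lambda$.

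\begin{remark}
Straightness was used only in \eqref{eq:gal}, where it turns all the waves $\tilde u_\alpha$ into solutions of one and the same equation. This is the step that we cannot carry out for curved characteristics.
\end{remark}

\section{Proof of Theorem~\ref{thm:main}, Corollary~\ref{cor:off} and Sharpness}\label{sec:main}

By a partition of unity we may assume that $\Omega$ and $\Omega'$ are small balls about the origin. We choose coordinates in which the characteristic through $z=0$ with parameter $\xi=0$ is the $t$-axis, and $\partial_x\partial_\xi\phi$ is invertible. The characteristic through $(X,0)$ with parameter $\xi$ then has the form $x=X+tV(X,\xi)$, where $V$ is smooth and $V(0,0)=0$.

\subsection{The geometry of Bourgain's condition}

\begin{lemma}\label{lem:bourgain}
Let $n\ge3$ and let $\phi$ be straight and positive definite. Then $\partial_\xi V$ is invertible. Near the origin, $\phi$ satisfies Bourgain's condition if and only if
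\begin{equation}\label{eq:concurrent}
V(X,\xi)=\beta(\xi)X+b(\xi)
\end{equation}
for a smooth scalar function $\beta$ and a smooth vector function $b$.
\end{lemma}

\begin{proof}
Let $M(t)=\partial_x\nabla_\xi\phi$ and $H(t)=\nabla_\xi^2\phi$, both evaluated along a characteristic. Differentiating the identity
\[
\nabla_\xi\phi(X+tV(X,\xi),t;\xi)=\nabla_\xi\phi(X,0;\xi)
\]
in $X$ and in $\xi$ gives $M(t)(I+t\,\partial_XV)=M(0)$ and $H(t)+tM(t)\,\partial_\xi V=H(0)$. Consequently
\begin{equation}\label{eq:H}
H(t)=H(0)-tM(0)(I+t\,\partial_XV)^{-1}\partial_\xi V .
\end{equation}
Thus $H'(0)=-M(0)\,\partial_\xi V$ and $H''(0)=2M(0)\,\partial_XV\,\partial_\xi V$. The first matrix is definite, so $\partial_\xi V$ is invertible.

Under Bourgain's condition it follows that $\partial_XV=\beta(X,\xi)I$ for a scalar $\beta$. Since $d\ge2$, for each $k$ we may pick $j\ne k$, and then $\partial_{X_k}\beta=\partial_{X_j}\partial_{X_k}V_j=0$. This gives \eqref{eq:concurrent}. Conversely, if \eqref{eq:concurrent} holds, then \eqref{eq:H} shows that $H(t)-H(0)$ is a scalar function times a fixed matrix. So Bourgain's condition holds.
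\end{proof}

Equation \eqref{eq:concurrent} says that the lines with parameter $\xi$ pass through a common point, possibly at infinity. The projective map $(x,t)\mapsto(x,t)/(1+\mu t)$ is a diffeomorphism near the origin, and it replaces $\beta$ by $\beta-\mu$. For the purpose of estimating tubes we may therefore assume that $\beta(0)=-1$. The common point is then
\[
y(\xi)=-\frac{(b(\xi),1)}{\beta(\xi)} .
\]
As $b(0)=0$ and $\nabla b(0)$ is invertible, $y$ is a local parametrization of a smooth graph $\Sigma=\{t=\Gamma(x)\}$. After a shear that fixes the $t$-axis, we have $\nabla\Gamma(0)=0$. Shrinking $\Omega$ and $\Omega'$ and extending $\Gamma$, we arrive at the following situation: $\Gamma$ is defined on $\R^d$, it has bounded second derivatives, $|\nabla\Gamma|\le\frac12$, and all the lines have slope at most $1$.

\subsection{The Kakeya estimate}

\begin{lemma}\label{lem:kakeya}
Let $\Sigma$ be as above. Consider lines of slope at most $1$ through $\delta$-separated points $y_T$ in a bounded subset of $\Sigma$. Let $T$ run over their $\delta$-neighbourhoods, and put $\rho=\sum_Tm_T\one_T$ with $m_T\ge0$. Then
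\[
\int_{|t|\lesssim1}\rho^{q_0}\lesssim\delta^{d-\varepsilon}\sum_Tm_T^{q_0}.
\]
\end{lemma}

\begin{proof}
Fix a small $c>0$, and split the tubes into $O(\delta^{-cd})$ families in each of which the points $y_T$ lie in a ball of radius $\delta^c$. Since $d(q_0-1)=1$, it suffices to treat one family, at the cost of a factor $\delta^{-c}$.

Let $\mathcal N_s$ be the $s$-neighbourhood of $\Sigma$, and put $A(s)=s^{-1}\int_{\mathcal N_s}\rho^{q_0}$. Apply Lemma~\ref{lem:nik} to the horizontal hyperplanes within $\delta^c$ of the centre of the ball, and average over them. This gives
\[
\int_{|t|\lesssim1}\rho^{q_0}\lesssim\delta^{-\eta}A(C\delta^c)
\]
for every $\eta>0$.

We next claim that, for $\delta\le s\le1$ and $s'=\max\{s^2,\delta\}$,
\begin{equation}\label{eq:chain}
A(s)\lesssim\delta^{-\eta}A(Cs').
\end{equation}
Cover $\mathcal N_s$ by boundedly overlapping balls $B$ of radius $2s$ centred on $\Sigma$. Let $\Pi$ be a hyperplane parallel to the tangent plane of $\Sigma$ at the centre of $B$, and at distance at most $s'$ from it. All the lines make an angle $\gtrsim1$ with $\Pi$. The tubes that meet $B$ cross $\Pi$ inside the dilate $CB$, and $\Pi\cap CB\subset\mathcal N_{Cs'}$. Apply Lemma~\ref{lem:nik} to these tubes and average over $\Pi$:
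\[
\frac1s\int_B\rho^{q_0}\lesssim\frac{\delta^{-\eta}}{s'}\int_{CB\cap\mathcal N_{Cs'}}\rho^{q_0}.
\]
Summing over $B$ proves \eqref{eq:chain}.

Starting from $s=C\delta^c$, we reach $s=O(\delta)$ after $O(\log\frac1c)$ applications of \eqref{eq:chain}. At that scale each $T\cap\mathcal N_s$ lies in a ball of radius $O(\delta)$ about $y_T$, and these balls have bounded overlap. Hence $A(s)\lesssim\delta^d\sum_Tm_T^{q_0}$. Choosing first $c$ and then $\eta$ small completes the proof.
\end{proof}

\subsection{The endpoint estimate}
Put $\delta=\lambda^{-1/2}$ and $r=\lambda^{1/2}$. Let $f_\theta=\chi_\theta f$, for a partition of unity at scale $\delta$. Every $\xi$-derivative of $\phi^\lambda$ is $O(r^2)$. By Lemma~\ref{lem:avg}(i), we may therefore replace $\phi^\lambda$ on each cap by its linear Taylor polynomial at $\xi_\theta$. Using Lemma~\ref{lem:avg}(ii) as well, we obtain for $z\in\Omega$
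\[
S_\lambda f(\lambda z)^2\lesssim\sum_\theta\big(|\mathcal Ff_\theta|^2*w_r\big)\big(\lambda\nabla_\xi\phi(z,\xi_\theta)\big)
\lesssim\delta^d\sum_\theta\int\one_{T(\theta,v)}(z)\,d\mu_\theta(v).
\]
Here $d\mu_\theta=(|\mathcal Ff_\theta|^2*w_r)\,dv$ has total mass $\lesssim\|f_\theta\|_2^2$, and
\[
T(\theta,v)=\{z\in\Omega:|\lambda\nabla_\xi\phi(z,\xi_\theta)-v|\le r\}.
\]
This set lies in the $O(\delta)$-neighbourhood of a characteristic with parameter $\xi_\theta$. After the change of variables made above, that characteristic passes through $y(\xi_\theta)$, and these points are $\gtrsim\delta$ apart.

Apply Minkowski's inequality with respect to the product of the normalized measures $\mu_\theta$, and then Lemma~\ref{lem:kakeya}. We get
\[
\int_{\lambda\Omega}(S_\lambda f)^{p_0}\lesssim\lambda^n\delta^{dq_0}\delta^{d-\varepsilon}\sum_\theta\|f_\theta\|_2^{p_0}
\lesssim\lambda^n\delta^{dq_0+d+1-\varepsilon}\|f\|_{p_0}^{p_0},
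\]
where we used H\"older's inequality in the form $\|f_\theta\|_2^{p_0}\lesssim\delta\|f_\theta\|_{p_0}^{p_0}$. Since $dq_0=d+1=n$, the right side equals $\delta^{-\varepsilon}\|f\|_{p_0}^{p_0}$. Together with Theorem~\ref{thm:square}, this proves \eqref{eq:endpoint}.

\subsection{Removal of the loss and the off-diagonal range}
The constant in \eqref{eq:endpoint} is uniform over families of phases and amplitudes with uniform derivative bounds, uniform lower bounds in the rank and definiteness conditions, and a common domain and support. Indeed, the proof uses no other information.

For $z_1$ near the support of $a$ and small $s>0$, the phases
\[
s^{-1}\big(\phi(z_1+sz,\xi)-\phi(z_1,\xi)\big),\qquad|z|\le2,
\]
form such a family. They are straight and satisfy Bourgain's condition. Applying \eqref{eq:endpoint} to them at scale $R=s\lambda$, and interpolating with the trivial $L^\infty$ bound, gives
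\[
\|T^\lambda f\|_{L^p(B_R)}\lesssim_\varepsilon R^\varepsilon\|f\|_p\qquad(p\ge p_0)
\]
for every ball $B_R$ of radius $1\le R\le\lambda$ and every amplitude. (For $R\sim\lambda$, use \eqref{eq:endpoint} directly.) By the $\varepsilon$-removal lemma for H\"ormander operators \cite[Section 12]{GHI}, these local estimates imply the global bound \eqref{eq:global} for all $p>p_0$. This completes the proof of Theorem~\ref{thm:main}.

Finally, interpolate an $L^{\tilde p}\to L^{\tilde p}$ bound with the trivial $L^1\to L^\infty$ bound. This gives an $L^q\to L^p$ bound for $p\ge\tilde p$ and $q'=p/(\tilde p-1)$, and smaller values of $q'$ follow from H\"older's inequality. Since $p_0-1=\frac{n+1}{n-1}$, Corollary~\ref{cor:off} follows from \eqref{eq:endpoint} with $\tilde p=p_0$, and from \eqref{eq:global} with $\tilde p\downarrow p_0$. \qed

\subsection{Sharpness}
The conditions $p\ge\frac{2n}{n-1}$ and $q'\le\frac{n-1}{n+1}p$ are already necessary for $E_S$, by stationary phase and Knapp's example.

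If Bourgain's condition fails at some point, then for a suitable amplitude the estimate $\|T^\lambda f\|_p\lesssim_\varepsilon\lambda^\varepsilon\|f\|_\infty$ fails for some $p>\frac{2n}{n-1}$ \cite[Theorem 1.1]{GWZ}. Thus \emph{a straight positive definite phase satisfies \eqref{eq:endpoint} for all amplitudes if and only if it satisfies Bourgain's condition}.

The second alternative does occur. Let $B$ be a positive definite matrix that is not scalar, and take, near the origin,
\[
\phi(x,t;\xi)=\tfrac12(x-\xi)\cdot(B+tI)^{-1}(x-\xi).
\]
The characteristics are the lines $x=\xi+(B+tI)v$, and $H=(B+tI)^{-1}$. So $\phi$ is straight and positive definite, but $\ddot H$ is not a multiple of $\dot H$. For this phase Theorem~\ref{thm:square} holds while \eqref{eq:endpoint} fails.

\section{Further consequences: examples and Carleson--Sj\"olin operators}\label{sec:examples}

\subsection{An explicit family of phases}
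Let $\omega_1,\dots,\omega_k$ span $\R^d$, and let $g_1,\dots,g_k$ be any smooth functions of two variables with $\partial_1g_j>0$. Define
\[
\phi(x,t;\xi)=\sum_{j=1}^k\int_0^{\omega_j\cdot\xi}g_j(\omega_j\cdot x+ct,\,c)\,dc .
\]
Then $\nabla_\xi\phi=\sum_jg_j\big(\omega_j\cdot(x+t\xi),\omega_j\cdot\xi\big)\,\omega_j$, so the characteristics are the lines on which $x+t\xi$ is constant. Along them, $H$ is an affine function of $t$, with
\[
\frac{dH}{dt}=\partial_x\partial_\xi\phi=\sum_j(\partial_1g_j)\,\omega_j\otimes\omega_j>0 .
\]
Hence Theorem~\ref{thm:main} applies. The paraboloid is the case in which the $\omega_j$ form an orthonormal basis and $g_j(s,c)=s$.

\subsection{Projective Finsler metrics}
The Bochner--Riesz problem reduces to the Carleson--Sj\"olin operator whose phase is the Euclidean distance \cite{CS}. The same estimate holds for every smooth solution of Hilbert's fourth problem \cite{Pog}.

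Let $F$ be a smooth, strongly convex Finsler metric on a convex domain $\mathcal D\subset\R^n$, and suppose that its geodesics are straight lines. Write $d_F(y,z)$ for the length of the segment from $y$ to $z$. Examples include all smooth strongly convex norms, the spherical and hyperbolic metrics in projective coordinates, and the Hilbert and Funk metrics of smooth strongly convex bodies.

\begin{corollary}\label{cor:finsler}
Let $n\ge3$, and let $a\in C_c^\infty(\mathcal D\times\mathcal D)$ be supported away from the diagonal. Then, for $p\ge\frac{2n}{n-1}$ and $\varepsilon>0$,
\[
\Big\|\int e^{i\lambda d_F(y,z)}a(z,y)f(y)\,dy\Big\|_{L^p(dz)}\lesssim_\varepsilon\lambda^{-\frac np+\varepsilon}\|f\|_{L^p}.
\]
\end{corollary}

\begin{proof}
Localize the amplitude, and foliate its $y$-support by parallel hyperplanes transversal to $z-y$. Parametrize one of them by $y(\xi)$, and put $\phi(z,\xi)=d_F(y(\xi),z)$. The first variation formula gives
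\[
\nabla_zd_F(y,z)=\partial_vF(z,z-y),\qquad\nabla_yd_F(y,z)=-\partial_vF(y,z-y).
\]
By the first identity, $\xi\mapsto\nabla_z\phi(z,\xi)$ parametrizes a piece of the dual unit sphere at $z$. This sphere is strongly convex, so $\phi$ is positive definite. By the second identity, the characteristics with parameter $\xi$ lie on the rays from $y(\xi)$. Thus $\phi$ is straight and \eqref{eq:concurrent} holds, so Bourgain's condition is satisfied. Apply \eqref{eq:endpoint}, which is uniform over the hyperplanes, and integrate using Minkowski's and H\"older's inequalities. Larger values of $p$ follow by interpolation with $L^\infty$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BHS} D. Beltran, J. Hickman and C. D. Sogge, \emph{Variable coefficient Wolff-type inequalities and sharp local smoothing estimates for wave equations on manifolds}, Anal. PDE \textbf{13} (2020), 403--433.

\bibitem{BCCLXZ} T. Borges, T. Chan, M. Chen, D. Liu, Y. Xi and Y. Zhan, \emph{Restriction and Kakeya maximal estimates in $\R^4$}, arXiv:2511.22824.

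\bibitem{Bou} J. Bourgain, \emph{$L^p$-estimates for oscillatory integrals in several variables}, Geom. Funct. Anal. \textbf{1} (1991), 321--374.

\bibitem{Car} A. Carbery, \emph{A remark on reverse Littlewood--Paley, restriction and Kakeya}, arXiv:1507.02515.

\bibitem{CS} L. Carleson and P. Sj\"olin, \emph{Oscillatory integrals and a multiplier problem for the disc}, Studia Math. \textbf{44} (1972), 287--299.

\bibitem{GLW} C. Gao, J. Li and L. Wang, \emph{A type of oscillatory integral operator and its applications}, Math. Z. \textbf{302} (2022).

\bibitem{GWZ} S. Guo, H. Wang and R. Zhang, \emph{A dichotomy for H\"ormander-type oscillatory integral operators}, Invent. Math. \textbf{238} (2024), 503--584.

\bibitem{Gut} L. Guth, \emph{Restriction estimates using polynomial partitioning II}, Acta Math. \textbf{221} (2018), 81--142.

\bibitem{GHI} L. Guth, J. Hickman and M. Iliopoulou, \emph{Sharp estimates for oscillatory integral operators via polynomial partitioning}, Acta Math. \textbf{223} (2019), 251--376.

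\bibitem{GIOW} L. Guth, A. Iosevich, Y. Ou and H. Wang, \emph{On Falconer's distance set problem in the plane}, Invent. Math. \textbf{219} (2020), 779--830.

\bibitem{Hor} L. H\"ormander, \emph{Oscillatory integrals and multipliers on $FL^p$}, Ark. Mat. \textbf{11} (1973), 1--11.

\bibitem{Mor} T. Moreira, \emph{Refinements on the Restriction and Kakeya problems range in $\R^4$}, arXiv:2610.06181.

\bibitem{Nad} A. Nadjimzadah, \emph{Bourgain's condition, sticky Kakeya, and new examples}, preprint, 2025.

\bibitem{OAI} OpenAI, manuscript proving Sogge's local smoothing conjecture for the wave equation in all dimensions, preprint, 2026.

\bibitem{Pog} A. V. Pogorelov, \emph{Hilbert's Fourth Problem}, Winston \& Sons, 1979.

\bibitem{PS} M. Pramanik and A. Seeger, \emph{$L^p$ regularity of averages over curves and bounds for associated maximal operators}, Amer. J. Math. \textbf{129} (2007), 61--103.

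\bibitem{Sog} C. D. Sogge, \emph{Propagation of singularities and maximal functions in the plane}, Invent. Math. \textbf{104} (1991), 349--376.

\bibitem{Ste} E. M. Stein, \emph{Some problems in harmonic analysis}, Proc. Sympos. Pure Math. \textbf{35}, Part 1, Amer. Math. Soc., 1979, 3--20.

\bibitem{Tao} T. Tao, \emph{The Bochner--Riesz conjecture implies the restriction conjecture}, Duke Math. J. \textbf{96} (1999), 363--375.

\bibitem{WW} H. Wang and S. Wu, \emph{Restriction estimates using decoupling theorems and two-ends Furstenberg inequalities}, arXiv:2411.08871.

\bibitem{Wan} X. Wang, \emph{OpenAI's proof of the local smoothing conjecture: a harmonic analytic perspective}, arXiv:2611.30274.

\end{thebibliography}

\end{document}
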